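\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{steps}[thm]{Steps}
\newtheorem{convention}[thm]{Convention}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\fl}{\mathrm{fl}}
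\newcommand{\eps}{\varepsilon}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}

\title[Featureless ground states]{Featureless Ground States of Quantum Magnets:\\ A Converse to the Lieb--Schultz--Mattis Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we show that a quantum magnet admits a featureless ground state whenever its lattice homotopy class vanishes. This holds in every dimension and for every space group. We construct a finite-range Hamiltonian, acting on the given spins and invariant under all spatial and internal symmetries, whose ground state is unique, gapped, and in the trivial phase. In particular, such a Hamiltonian exists for spin $1/2$ on the honeycomb lattice and for integer spins on any crystal. We first build an approximately symmetric state as a superposition of random tilings by singlet clusters, using ancillas which are afterwards erased. We then compress a parent Hamiltonian of this state to the original spins and average it over the symmetry group. Finally, an infinite sequence of disentangling circuits shows that the averaged Hamiltonian is gapped.
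\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Theorems of Lieb--Schultz--Mattis type constrain the ground states of a quantum magnet using only its symmetries and the arrangement of its spins \cite{LSM,AL,Oshikawa,Hastings,NS,OTT}. For instance, a magnet with one spin $1/2$ per unit cell cannot have a ground state which is symmetric, gapped and free of topological order. A ground state with these three properties is called \emph{featureless}. The converse problem asks whether a featureless ground state exists when no such constraint applies.

Po, Watanabe, Jian and Zaletel \cite{PWJZ} gave this problem a precise form. They allow spins to be moved, split and fused in any way that respects the space group, and they only remember whether a spin is integer or half-integer. The resulting equivalence class is the \emph{lattice homotopy class} of the magnet. They conjectured that it accounts for all constraints of Lieb--Schultz--Mattis type. The obstructions coming from a non-zero class are studied in \cite{PWJZ,ET}, and a recent treatment of two-dimensional obstructions is given in \cite{YK}.

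Our concern is the other half of this picture, that nothing else obstructs a featureless ground state. This is easy if one may enlarge the single-site Hilbert spaces, since one can then place a singlet along each path of the homotopy. A magnet, however, comes with its own Hilbert spaces, and for these the question has been open even in the simplest cases.

\begin{ex}\label{ex:honey}
Place a spin $1/2$ on each site of the honeycomb lattice. The lattice homotopy class vanishes, because each spin can be split in three and the pieces fused in pairs on the bonds. But there is no symmetric product of finite singlet clusters. Indeed, a cluster containing two sites would be invariant under the threefold rotations about both, and so would be infinite.

A candidate wave function for the related problem of bosons at half filling was proposed in \cite{Kimchi}. Candidates with full spin rotation symmetry were studied in \cite{JZ,Kim}. The evidence that these are featureless is numerical, and we know of no earlier proof that any fully symmetric Hamiltonian for this magnet has a unique gapped ground state.
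\end{ex}

\begin{ex}
The construction of Affleck, Kennedy, Lieb and Tasaki \cite{AKLT} gives symmetric candidates when the spin is matched to the coordination number. Proving a gap for these models is hard. For spin $3/2$ on the honeycomb lattice, it was done with computer assistance in \cite{LSW,PW}. For spin $1$ on the square lattice the construction does not apply, and featureless wave functions were proposed in \cite{JZ}.
\end{ex}

We now describe our results. A \emph{magnet} consists of a space group $\Gamma$, a $\Gamma$-invariant set of sites $\Lambda\subset\R^d$, and a compact group $G$ of internal symmetries, which may include time reversal. Each site carries a charge in a finite abelian group. We call the magnet \emph{null-homotopic} if these charges are the divergence of a $\Gamma$-invariant flow. This is the vanishing of the lattice homotopy class. Precise definitions are in Section~\ref{sec:magnets}.

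\begin{thm*}[\ref{thm:main}]
Every null-homotopic magnet has a finite-range Hamiltonian, invariant under $\Gamma\times G$, with the following properties.
\begin{enumerate}[(a)]
\item It has a unique ground state $\omega$ in infinite volume, and $\omega$ is gapped.
\item After stacking with a factorized state, $\omega$ is obtained from a factorized state by a locally generated automorphism.
\item On all large tori, its ground state is non-degenerate and uniformly gapped.
\end{enumerate}
\end{thm*}

The Hamiltonian acts on the given spins only. Stacking enters only in (b), where it is part of the usual definition of the trivial phase.

\begin{cor*}[\ref{cor:spins}]
There are such Hamiltonians, invariant under spin rotations, time reversal and the full space group, for spin $1/2$ on the honeycomb lattice and for integer spins on any crystal in any dimension.
\end{cor*}

Two steps of our proof have counterparts in work of Beaudry, Hermele, Moreno, Pflaum, Qi and Spiegel \cite{BHMPQS}. In \cite[\S 2]{BHMPQS}, an isometric embedding of single-site Hilbert spaces induces a unital completely positive map of quasi-local algebras in the opposite direction. There, this map is used to define stabilization by factorized states. We use a map of this kind to undo stabilization. In \cite[\S 4]{BHMPQS}, loops of pure states are contracted by infinitely many disentangling steps, performed in time intervals of length $2^{-n}$. We use the same time intervals, but our $n$th step acts everywhere at the $n$th length scale instead of on the $n$th site. This makes the limit a locally generated automorphism, and it lets us keep track of a spectral gap.

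\begin{steps}
Fix a large length $R$. The Hamiltonian is obtained as follows.
\begin{enumerate}
\item Stack with a symmetric factorized state of ancillas, which we view as a superposition of sparse random sets of \emph{markers}.
\item Tile the lattice by the Voronoi cells of the markers. Use the flow to make each cell neutral, and prepare an invariant vector on each cell.
\item Choose these vectors so that the markers can be read off from the spins, and use this to erase the ancillas. The result is a state prepared by a circuit of range $O(R)$. On balls of radius $O(R)$, it is symmetric up to an error which tends to zero with $1/R$.
\item Compress a term of its parent Hamiltonian to the original spins, and average over $\Gamma\times G$.
\item Disentangle the averaged Hamiltonian.
\end{enumerate}
\end{steps}

Some of the ingredients have a history. Equivariant constructions from random markers are standard in probability, see for example \cite{HP}. Restoring a symmetry by superposing patterns that break it is the idea behind resonating valence bonds and decorated domain walls \cite{CLV}. The last step is a gap stability theorem of a familiar kind \cite{Yarotsky,BHM,MZ}, and its proof is an iteration in the spirit of \cite{BHM}. We include the proof because we need uniqueness among all infinite-volume ground states, with constants independent of the local dimension. The new points are the erasure of the markers, and the observation that approximate symmetry at a single length scale is enough.

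\begin{rem}
We prove that the vanishing of the lattice homotopy class is sufficient, and we make no claim about necessity. For some symmetry groups, a non-zero class is expected to be compatible with a symmetry protected phase \cite{ET}. Also, the range of our interactions is finite but very large. Whether there is a featureless nearest-neighbor model in Example~\ref{ex:honey} remains open.
\end{rem}

\begin{convention}
We write $B(y,r)$ for a closed ball. A set is \emph{$s$-separated} if distinct points are at distance at least $s$. The letters $c,C$ denote positive constants which may change from line to line. They never depend on $R$.
\end{convention}

\section{Magnets and lattice homotopy}\label{sec:magnets}

This section sets up the objects which appear in the main theorem.

\subsection{Featureless Hamiltonians}

\begin{defn}
A \emph{magnet} consists of the following data.
\begin{enumerate}[(a)]
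\item A discrete cocompact group $\Gamma$ of isometries of $\R^d$, $d\geq 1$, and a non-empty, locally finite, $\Gamma$-invariant set $\Lambda\subset\R^d$. We denote the orbits in $\Lambda$ by $\Lambda_1,\dots,\Lambda_m$.
\item For each orbit $\Lambda_s$, a Hilbert space $\cH_s$ of finite dimension $q_s\geq 2$, which is placed on every site of that orbit.
\item A compact group $G$ with a closed subgroup $G_0$ of index at most two, and a continuous action of $G$ on each $\cH_s$. Elements of $G_0$ act by unitaries of determinant one, and the other elements act by antiunitaries.
\end{enumerate}
\end{defn}

The determinant condition is a normalization, which can be arranged by replacing the symmetry group with a finite extension. By Bieberbach's theorem, the translations in $\Gamma$ form a lattice of finite index. So each $\Lambda_s$ is a finite union of cosets of a lattice.

Let $\fA$ be the quasi-local algebra. The group $\Gamma$ permutes the tensor factors and $G$ acts on each of them. This gives an action of $\Gamma\times G$ on $\fA$ by linear or antilinear $*$-automorphisms. A positive functional is \emph{invariant} if its values on self-adjoint elements are invariant. Actions with spin-orbit coupling are covered by passing to subgroups of $\Gamma\times G$.

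A \emph{symmetric Hamiltonian} is a formal sum
\[H=\sum_{\gamma\in\Gamma}\gamma(h),\]
where $h$ is a $G$-invariant self-adjoint local observable. If $\bL\subset\Gamma$ is a lattice of translations of rank $d$ with no short non-zero vectors, then $H_\bL=\sum_{\gamma\in\bL\backslash\Gamma}\gamma(h)$ is an operator for the finite system on the torus $\R^d/\bL$.

A state $\omega$ is a \emph{ground state} if $\omega(A^*[H,A])\geq0$ for all local $A$. Ground states exist, as limits of finite-volume ground states \cite[\S 6.2.7]{BR}. We say that $\omega$ has \emph{gap at least $\Delta$} if, for all local $A$,
\[\omega(A^*[H,A])\geq\Delta\big(\omega(A^*A)-|\omega(A)|^2\big).\]
For a finite system, these notions have their usual spectral meaning.

A \emph{circuit} is an automorphism composed of finitely many layers, each of which is conjugation by unitaries with disjoint supports of bounded diameter. An automorphism is \emph{locally generated} if it is the endpoint of a pointwise continuous path $\alpha_t$, starting at the identity, which is generated by a time-dependent interaction $\Phi_t$ in the sense that $\partial_t\alpha_t(A)=i[\Phi_t,\alpha_t(A)]$. Here we require that, for every $p$, the terms of $\Phi_t$ which contain a given site and have diameter at least $r$ have total norm $O((1+r)^{-p})$, uniformly in the site and in $t$. Circuits are locally generated. A state is \emph{factorized} if it is a product of pure single-site states.

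\begin{defn}\label{defn:featureless}
A symmetric Hamiltonian $H$ is \emph{featureless} if the following hold.
\begin{enumerate}[(a)]
\item It has exactly one ground state $\omega$, and $\omega$ has a positive gap.
\item There is a periodic system of ancilla qubits, with a factorized state $\omega_0$, such that $\omega\otimes\omega_0$ is the composite of a factorized state with a locally generated automorphism.
\item There is $\Delta>0$ such that, whenever all non-zero vectors of $\bL$ are long enough, the lowest eigenvalue of $H_\bL$ is simple and the gap above it is at least $\Delta$.
\end{enumerate}
\end{defn}

By uniqueness, the state $\omega$ is invariant under $\Gamma\times G$.

\subsection{Charges}

Let $\cS\subset\N^m$ be the set of those $n$ for which $\bigotimes_s\cH_s^{\otimes n_s}$ contains a non-zero $G$-fixed vector. It is enough to have a $G_0$-fixed vector, since the antiunitary elements all act on the $G_0$-fixed subspace by the same antilinear involution. The set $\cS$ is closed under addition. If $e_s$ denotes the standard basis vector, then $q_se_s\in\cS$, because $G_0$ fixes the totally antisymmetric vector in $\cH_s^{\otimes q_s}$.

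\begin{defn}
The \emph{charge group} is the finite abelian group $Z=\Z^m/\langle\cS\rangle$. The \emph{charge} $a_x\in Z$ of a site $x\in\Lambda_s$ is the class of $e_s$. A finite set of sites is \emph{neutral} if its charges add up to zero.
\end{defn}

\begin{lem}\label{lem:neutral}
There is an integer $n_0$ such that every neutral set with at least $n_0$ sites in each orbit carries a $G$-fixed unit vector.
\end{lem}

\begin{proof}
Let $Q=\bigoplus_sq_s\Z$. The image of $\cS$ in the finite group $\Z^m/Q$ is closed under addition, so it is the subgroup $\langle\cS\rangle/Q$. Choose a representative in $\cS$ for each of its elements, and let $n_0$ bound their coordinates. An element of $\langle\cS\rangle$ whose coordinates are all at least $n_0$ is one of these representatives plus a non-negative combination of the $q_se_s$. Hence it lies in $\cS$.
\end{proof}

\begin{ex}\label{ex:su2}
Let $G=SU(2)\times\Z/4$, where the generator of $\Z/4$ acts by time reversal, and let each $\cH_s$ be irreducible. The $G_0$-fixed vectors are the singlets. Two equal spins form a singlet, and so do three equal integer spins. If $j\geq j'$ are half-integers, then three spins $j$ and one spin $j'$ form a singlet, since $j-j'$ occurs in both $j\otimes j$ and $j\otimes j'$. A singlet always involves an even number of half-integer spins. Therefore $Z=0$ if all spins are integers. Otherwise $Z=\Z/2$, and the charge of a spin $j$ is $2j$ modulo $2$.
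\end{ex}

\begin{defn}\label{defn:null}
A magnet is \emph{null-homotopic} if there is a locally finite $\Gamma$-invariant set $\cV\supset\Lambda$ and a $\Gamma$-invariant function $\kappa\colon\cV\times\cV\to Z$ such that:
\begin{enumerate}[(a)]
\item $\kappa(u,v)=-\kappa(v,u)$ and $\kappa(u,u)=0$;
\item there is $r_0$ such that $\kappa(u,v)=0$ whenever $|u-v|>r_0$;
\item $\sum_v\kappa(u,v)=a_u$ for all $u\in\cV$, where $a_u=0$ for $u\notin\Lambda$.
\end{enumerate}
\end{defn}

A symmetric process which moves, splits and fuses charges until none is left gives such a flow. One lets $\kappa(u,v)$ be the net charge moved from $u$ to $v$. Conversely, given $\kappa$, one moves the charge $\kappa(u,v)$ from $u$ to the midpoint of $u$ and $v$, where it cancels against $\kappa(v,u)$. So this is the vanishing of the class of \cite{PWJZ}.

\section{Approximately symmetric states}\label{sec:approx}

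We fix a null-homotopic magnet and a flow $\kappa$. Our aim in this section is Proposition~\ref{prop:approx}, which provides a circuit whose output is nearly symmetric on the scale of the range of the circuit.

Let $q=q_1$, and let $\xi\in\cH_1^{\otimes q}$ be a totally antisymmetric unit vector, with phase chosen so that it is $G$-fixed. It is not a product vector. So there is $\lambda<1$ such that $\ket\xi\bra\xi$ has expectation at most $\lambda$ in every product of $q$ single-site states, pure or mixed.

\subsection{Markers}

A marker will leave its trace on the spins in the shape of a finite set which has small overlap with all of its images under $\Gamma$.

\begin{lem}\label{lem:sidon}
For every $n\geq2$, there is a set $\sM\subset\Lambda_1\cap B(0,Cn^{d+3})$ with $n$ elements such that $|\gamma\sM\cap\sM|\leq d+1$ for all $\gamma\neq1$ in $\Gamma$.
\end{lem}

\begin{proof}
For large $r$, the ball $B(0,r)$ contains at least $cr^d$ points of $\Lambda_1$. At most $Cr^{d-1}$ of them lie on any given sphere or hyperplane, as one sees by covering them with parallel lattice lines.

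Choose points one at a time, so that all pairwise distances are different and any $d+1$ or fewer points are affinely independent. Each new point must avoid at most $n^3$ spheres and $n^2+n^d$ hyperplanes. This is possible for $r=Cn^{d+3}$.

Suppose that $\gamma$ maps $d+2$ points of $\sM$ into $\sM$. Since distances are different, $\gamma$ preserves each pair of these points. There are at least three of them, so $\gamma$ fixes each one. An isometry which fixes $d+1$ affinely independent points is the identity.
\end{proof}

From now on $R$ is large, and we set
\[J=\lceil(\log R)^3\rceil,\qquad k=\lceil(\log R)^5\rceil,\qquad\ell=\sqrt R,\qquad p=\frac{\log R}{JR^d}.\]
Take $\sM$ as in Lemma~\ref{lem:sidon} with $Jkq$ elements. Divide it into sets $\sM_1,\dots,\sM_J$, each consisting of $k$ disjoint ordered $q$-tuples.

The charges of sites generate $Z$. So, for $1\leq j\leq J$ and $z\in Z$, we can choose a set $F_{j,z}\subset\Lambda$ of at most $|Z|$ sites with total charge $z$. We take $F_{j,0}=\emptyset$, and we take these sets disjoint from one another and from $\sM$. All of this can be done inside a ball $B(0,\rho)$ with $1\leq\rho\leq(\log R)^C$.

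Let $I=\Gamma\times\{1,\dots,J\}$, with $\Gamma$ acting by left multiplication. An index $i=(\gamma_i,j_i)$ has \emph{position} $y_i=\gamma_i(0)$ and \emph{label} $j_i$. We write $I(y,r)$ for the set of indices with position in $B(y,r)$. For large $r$, its size is between $cJr^d$ and $CJr^d$. A \emph{configuration} is a subset $\eta\subset I$, and the elements of $\eta$ are its \emph{markers}. Let $\bP$ be the measure under which each index is a marker independently with probability $p$.

\begin{defn}
A configuration is \emph{regular} on a ball $B$ if:
\begin{enumerate}[(a)]
\item any two markers in $B$ have different labels and are more than $\ell$ apart;
\item every ball of radius $R$ contained in $B$ contains a marker.
\end{enumerate}
\end{defn}

Regularity depends only on the markers in $B$, and it passes to smaller balls.

\begin{lem}\label{lem:regular}
For fixed $K$, the probability of being regular on $B(y,KR)$ tends to $1$ as $R\to\infty$, uniformly in $y$.
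\end{lem}

\begin{proof}
In this ball, the expected number of pairs of markers with equal labels is $O((\log R)^2/J)$. The expected number of pairs within distance $\ell$ is $O((\log R)^2\ell^d/R^d)$. For (b), it suffices that each of a bounded number of balls of radius $R/2$ contains a marker. Such a ball is empty with probability at most $(1-p)^{cJR^d}\leq R^{-c}$.
\end{proof}

\subsection{Neutral cells}

Fix a configuration $\eta$. A marker $i$ \emph{owns} a point $u\in\cV$ if $|u-y_i|\leq R$ and the pair $(|u-y_i|,j_i)$ is lexicographically smaller than the corresponding pair of every other marker. Let $V_i$ be the set of points owned by $i$. For markers $i,i'$, define
\[\fl(i,i')=\sum_{u\in V_i,\ v\in V_{i'}}\kappa(u,v).\]
This flux is antisymmetric. It vanishes if $i=i'$ or $|y_i-y_{i'}|>3R$.

We cancel the flux by having the marker with the smaller label hand over some sites. Put
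\[F(i,i')=\begin{cases}\gamma_iF_{j_{i'},\,\fl(i,i')}&\text{if }j_i<j_{i'},\\ \emptyset&\text{otherwise.}\end{cases}\]
Call a marker $i$ \emph{active} if $\eta$ is regular on $B(y_i,10R)$. The \emph{cell} of an active marker is
\[C_i=\Big((\Lambda\cap V_i)\setminus\bigcup_{i'}F(i,i')\Big)\cup\bigcup_{i'}F(i',i).\]

\begin{lem}\label{lem:cells}
Cells have the following properties.
\begin{enumerate}[(a)]
\item Whether $i$ is active, and its cell if it is, depend only on $\eta\cap I(y_i,10R)$. The construction commutes with $\Gamma$, and $C_i\subset B(y_i,4R)$.
\item The cell $C_i$ is neutral. It contains $\gamma_i\sM$ and every site $x$ with $\rho<|x-y_i|<\ell/2$.
\item The cells of different active markers are disjoint.
\item If $\eta$ is regular on $B(x,14R)$ for a site $x$, then $x$ lies in a cell.
\end{enumerate}
\end{lem}

\begin{proof}
Only markers within $3R$ of $y_i$ contribute to $C_i$, and the points that they own are determined by the markers within $5R$ of $y_i$. This gives (a).

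Let $i$ be active. By regularity, every point of $\cV$ within $9R$ of $y_i$ has an owner. Let $i'$ be a marker within $3R$ of $y_i$. It owns all points at distance less than $\ell/2$ from $y_{i'}$. The markers within $3R$ of $y_{i'}$ have different labels. Consequently,
\begin{equation}\label{eq:hand}
\text{the sets $F(i',i'')$, as $i''$ varies, are disjoint subsets of $\Lambda\cap V_{i'}$.}
\end{equation}
By Definition~\ref{defn:null}, the total charge of $\Lambda\cap V_i$ is $\sum_{i'}\fl(i,i')$. If $j_{i'}>j_i$, removing $F(i,i')$ subtracts $\fl(i,i')$. If $j_{i'}<j_i$, adding $F(i',i)$ adds $\fl(i',i)=-\fl(i,i')$. So $C_i$ is neutral. The removed sites lie in $B(y_i,\rho)\setminus\gamma_i\sM$, and (b) follows.

For (c), let $x\in C_i$ and let $i'$ be the owner of $x$. If $x$ lies in some $F(i',i'')$, then $i''$ is unique by \eqref{eq:hand}, and $i=i''$. Otherwise $i=i'$. In both cases $x$ determines $i$.

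In (d), the site $x$ has an owner $i'$, and all markers within $4R$ of $x$ are active. Either $x\in C_{i'}$, or $x\in F(i',i)\subset C_i$ for such a marker $i$.
\end{proof}

Next we choose a vector on each cell. Say that two different sites of $\Lambda_1$ are \emph{close} if their distance is at most $2\rho$.

\begin{lem}\label{lem:vectors}
Let $(j,C)$ be of the form $(j_i,\gamma_i^{-1}C_i)$ for an active marker $i$. There is a partition of $C$ into \emph{groups}, and a unit vector $\psi(j,C)$ on $C$ which is a tensor product of $G$-fixed vectors on the groups, such that:
\begin{enumerate}[(a)]
\item each of the $k$ tuples of $\sM_j$ is a group, and carries the vector $\xi$;
\item no other group contains two close sites of $\Lambda_1$.
\end{enumerate}
\end{lem}

\begin{proof}
We use the theorem of Hajnal and Szemer\'edi \cite{HS}: a graph with $nq$ vertices and all degrees less than $n$ can be partitioned into $n$ independent sets of size $q$.

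Let $E=(C\cap\Lambda_1)\setminus\sM_j$. By Lemma~\ref{lem:cells}(b), $|E|\geq c\ell^d$, while each site is close to at most $C\rho^d$ others. Choose $n'$ with $n_0\leq n'<n_0+q$ and $n'\equiv|E|$ modulo $q$. Choose $n'$ sites of $E$, no two of them close. For large $R$, the theorem just quoted divides the rest of $E$ into $q$-tuples containing no close pair. Put $\xi$ on each of these tuples and on each tuple of $\sM_j$.

The last group consists of the $n'$ chosen sites together with $C\setminus\Lambda_1$. It is neutral, because $C$ and all the tuples are. It has at least $n_0$ sites in each orbit, so Lemma~\ref{lem:neutral} provides a $G$-fixed vector on it.
\end{proof}

We make one such choice for each pair $(j,C)$. For an active marker $i$, we then define
\[\psi_i=\gamma_i\,\psi(j_i,\gamma_i^{-1}C_i).\]
Since $\Gamma$ acts freely on $I$, these vectors are covariant under $\Gamma$, including their phases.

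\subsection{The circuit}

For each $i\in I$, place an ancilla qubit at $y_i$. The group $\Gamma$ permutes the ancillas, $G_0$ acts trivially on them, and antiunitary elements act by complex conjugation. We identify their basis vectors with configurations. Choose a unit vector in each $\cH_s$, and let $\varphi_0$ be the factorized state with these \emph{reference vectors} on the spins and with $\ket0$ on the ancillas. It is invariant under $\Gamma$, though not in general under $G$. The circuit has three stages.

\emph{Creating markers.} Rotate each ancilla from $\ket0$ to $\sqrt{1-p}\,\ket0+\sqrt p\,\ket1$.

\emph{Preparing cells.} For each pair $(j,C)$, choose a unitary $u(j,C)$ on $C$ which sends the reference vector to $\psi(j,C)$. Let $U_i$ be the gate, controlled by the ancillas in $I(y_i,10R)$, which applies $\gamma_i\,u(j_i,\gamma_i^{-1}C_i)\,\gamma_i^{-1}$ if $i$ is an active marker and does nothing otherwise. By Lemma~\ref{lem:cells}, these gates commute and $U_i$ is supported in $B(y_i,10R)$. Apply all of them.

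\emph{Erasing markers.} Let $\Pi_i$ be the product of the projections $\ket\xi\bra\xi$ on the $k$ tuples of $\gamma_i\sM_{j_i}$. Let
\[W_i=\Pi_i\otimes\sigma^x_i+(1-\Pi_i)\otimes1,\]
where $\sigma^x_i$ flips the ancilla $i$. This gate is supported in $B(y_i,\rho)$. Divide the $W_i$ in any way into at most $CJ\rho^d$ layers of gates with disjoint supports, and apply the layers in turn. Since $CJ\rho^{d+1}$ is much smaller than $R$, this stage enlarges supports by at most $R$.

Let $\beta$ be the resulting automorphism in the Heisenberg picture, so that the prepared state is $\varphi=\varphi_0\circ\beta$. Both $\beta$ and $\beta^{-1}$ enlarge supports by at most $21R$.

The gates are covariant under $\Gamma$. They therefore descend to every torus $\R^d/\bL$ whose periods are long enough, where we choose the layers of the last stage anew. We write $\beta_\bL$ and $\varphi_\bL$ for the result, and we include the infinite system as the case $\bL=0$. Balls in a torus which lift isometrically are identified with their lifts.

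\begin{prop}\label{prop:approx}
Fix $K\geq1$. There are numbers $\delta_R\to0$ and, for each $y\in\R^d$, a positive functional $\sigma_y$ on the algebra of spins and ancillas in $B(y,KR)$, such that:
\begin{enumerate}[(a)]
\item $\sigma_{\gamma y}((\gamma,g)A)=\sigma_y(A)$ for all $(\gamma,g)\in\Gamma\times G$ and all self-adjoint $A$;
\item $\sigma_y$ is supported on the subspace in which all ancillas are $\ket0$;
\item if the non-zero vectors of $\bL$ have length at least $10(K+40)R$, then the restriction of $\varphi_\bL$ to $B(y,KR)$ is within $\delta_R$ of $\sigma_y$ in norm.
\end{enumerate}
\end{prop}

\begin{proof}
We work with the finite system in $B=B(y,(K+40)R)$. Put
\[S=I(y,(K+1)R),\qquad S'=I(y,(K+30)R).\]
To compute $\varphi_\bL$ on $B(y,KR)$, it is enough to rotate the ancillas in $B$, apply the $U_i$ for $i\in S'$, and apply the $W_i$ for $i\in S$. All other gates lie outside the light cone. So this restriction is given by the vector
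\[\Phi=W_S\sum_\eta\sqrt{\bP(\eta)}\;\ket\eta\otimes\Psi(\eta).\]
Here $\eta$ runs over the configurations in $B$, and $W_S$ is the product of the $W_i$, $i\in S$, in some order. The vector $\Psi(\eta)$ is the tensor product of the $\psi_i$ for the active markers $i\in S'$ with the reference vectors on the remaining sites. We define
\[\Phi_y=\sum_{\eta\text{ regular on }B}\sqrt{\bP(\eta)}\;\ket{\eta\setminus S}\otimes\Psi(\eta),\]
and let $\sigma_y$ be the restriction of its vector functional to $B(y,KR)$. Property (b) is clear. So is covariance under $\Gamma$, since $\gamma\Phi_y=\Phi_{\gamma y}$.

Suppose that $\eta$ is regular on $B$. Then all of its markers in $S'$ are active. By Lemma~\ref{lem:cells}(d), their cells cover the sites in $B(y,(K+26)R)$.

We first prove (c). Let $i\in S$. If $i\in\eta$, then $\Pi_i\Psi(\eta)=\Psi(\eta)$. Suppose that $i\notin\eta$. Since $\ell>4\rho$, there is at most one marker $i'$ for which $\gamma_{i'}\sM_{j_{i'}}$ meets $\gamma_i\sM_{j_i}$. The intersection has at most $d+1$ points. This follows from Lemma~\ref{lem:sidon} if $\gamma_i\neq\gamma_{i'}$, and otherwise the two sets are disjoint. Thus at least $k-d-1$ of the tuples tested by $\Pi_i$ avoid the tuples of all markers. Their sites are pairwise close, so by Lemma~\ref{lem:vectors}(b) they lie in pairwise different groups. The reduced state of $\Psi(\eta)$ on these sites is then a product of single-site states. It follows that
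\[\|\Pi_i\Psi(\eta)\|^2\leq\lambda^{k-d-1}.\]

In either case, $W_i$ resets the ancilla $i$ to $\ket0$ and leaves $\Psi(\eta)$ unchanged, up to an error of norm at most $2\lambda^{(k-d-1)/2}$. Telescoping over the gates gives
\[\big\|W_S\big(\ket\eta\otimes\Psi(\eta)\big)-\ket{\eta\setminus S}\otimes\Psi(\eta)\big\|\leq2|S|\,\lambda^{(k-d-1)/2}.\]
A regular configuration has at most $J$ markers, so there are at most $(CJR^d)^J\leq\exp(C(\log R)^4)$ of them. Hence
\[\|\Phi-\Phi_y\|\leq\bP(\eta\text{ is not regular on }B)^{1/2}+2|S|\,e^{C(\log R)^4}\lambda^{(k-d-1)/2}.\]
This tends to zero by Lemma~\ref{lem:regular} and the choice of $k$, which proves (c).

It remains to check invariance under $G$. Fix $\zeta$, and consider the regular $\eta$ with $\eta\setminus S=\zeta$. Call a marker in $S'$ \emph{outer} if its distance from $y$ exceeds $(K+11)R$, and \emph{inner} otherwise. By Lemma~\ref{lem:cells}(a), the outer markers, their cells and their vectors depend only on $\zeta$. The inner cells lie in $B(y,(K+15)R)$, and they fill up the part of this ball not covered by outer cells. So their union $C(\zeta)$ also depends only on $\zeta$, and it contains all sites in $B(y,KR)$. Therefore
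\[\Phi_y=\sum_\zeta\ket\zeta\otimes\Psi_{\mathrm{in}}(\zeta)\otimes\Psi_{\mathrm{out}}(\zeta),\]
where $\Psi_{\mathrm{in}}(\zeta)$ is a vector on $C(\zeta)$. It is a real linear combination of $G$-fixed vectors, so it is $G$-fixed. Different $\zeta$ are distinguished by ancillas outside $B(y,KR)$. Thus $\sigma_y$ is a sum of $G$-invariant functionals.
\end{proof}

\section{Disentangling and the spectral gap}\label{sec:gap}

In this section we leave symmetries aside and prove the stability result that we need.

Let $\cX$ be a $1$-separated subset of $\R^d$ or of a flat $d$-torus, and write $\cX(v,r)=\cX\cap B(v,r)$. Comparing volumes, an $s$-separated set has at most $(2r/s+1)^d$ points in a ball of radius $r$. Each $v\in\cX$ carries a finite-dimensional Hilbert space with a reference unit vector. We assume no bound on the dimensions.

Let $\Omega$ be the product of the reference vectors and $\varphi_0$ its state. For finite $X\subset\cX$, let $P_X$ be the projection onto the reference vector $\Omega_X$ of $X$. Put
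\[n_v=1-P_{\{v\}},\qquad N_X=\sum_{v\in X}n_v,\qquad N=\sum_{v\in\cX}n_v.\]
A self-adjoint operator $O$ supported in $X$ is \emph{diagonal} if $OP_X=0$. In that case,
\begin{equation}\label{eq:diag}
\pm O\leq\|O\|(1-P_X)\leq\|O\|N_X.
\end{equation}
A vector is \emph{excited within $X$} if it is the tensor product of a vector on $X$ with the reference vectors elsewhere.

\begin{thm}\label{thm:stability}
Given $d$ and $r,M\geq1$, there is $\eps>0$ with the following property. For each $v\in\cX$, let $f_v$ and $w_v$ be self-adjoint operators supported in $\cX(v,r)$ such that
\[f_v\text{ is diagonal},\qquad n_v\leq f_v\leq M,\qquad\|w_v\|\leq\eps.\]
Then $H=\sum_v(f_v+w_v)$ has a unique ground state. It has gap at least $1/2$, and it equals $\varphi_0\circ\alpha$ for a locally generated automorphism $\alpha$.
\end{thm}

\begin{proof}
In this proof, constants depend only on $d,r,M$. Let
\[M'=M(2r+1)^d+1,\qquad\theta=1-\frac1{2M'},\qquad\eps_n=\eps^{(3/2)^n},\]
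and let $k_n$ be the least positive integer with $\theta^{k_n}\leq\eps_n$. Define lengths by
\[L_0=r,\qquad L_n'=(2k_n+1)L_n,\qquad L_{n+1}=(4\cdot9^d+3)L_n'.\]
For small $\eps$ we have $\log L_{n+1}\leq C(n+1)^2\log\log(1/\eps)$. Hence, for every fixed exponent $a$,
\begin{equation}\label{eq:small}
\sum_{n\geq0}2^nL_{n+1}^a\,\eps_n^{1/2}\quad\text{is finite, and tends to $0$ as $\eps\to0$.}
\end{equation}
We will take $\eps$ so small that finitely many of these sums are small.

We construct circuits $\alpha_n$, with $\alpha_0=\mathrm{id}$, such that
\begin{equation}\label{eq:induction}
\alpha_n(H)=D_n+\sum_vw_{v,n},\qquad D_n=\sum_v\Big(f_v+\sum_{m<n}e_{v,m}\Big).
\end{equation}
Here $w_{v,n}$ is self-adjoint, is supported in $\cX(v,L_n)$, and has norm at most $\eps_n$. The operator $e_{v,m}$ is diagonal, is supported in $\cX(v,L_{m+1})$, and has norm at most $\eps_m^{1/2}$. The equality is understood up to regrouping terms and adding scalars, which does not affect commutators with local observables. By \eqref{eq:small}, we may assume that
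\begin{equation}\label{eq:half}
\sum_m\eps_m^{1/2}(2L_{m+1}+1)^d\leq\tfrac12.
\end{equation}
Then \eqref{eq:diag} gives, on vectors excited within finite sets,
\begin{equation}\label{eq:form}
\tfrac12N\leq D_n\leq M'N.
\end{equation}

\emph{Step 1: the linearized problem.} Assume \eqref{eq:induction} for some $n$. On finitely excited vectors orthogonal to $\Omega$, the operator $T=N^{-1/2}D_nN^{-1/2}$ satisfies $\frac12\leq T\leq M'$, so $\|1-T/M'\|\leq\theta$. If a vector is excited within $X$, the terms of $D_n$ which do not meet $X$ annihilate it. So $T$ enlarges the excited set by at most $2L_n$.

Let $\mu_v=\varphi_0(w_{v,n})$ and $\xi_v=(w_{v,n}-\mu_v)\Omega$, and define
\[b_v=\frac1{M'}N^{-1/2}\sum_{j<k_n}(1-T/M')^jN^{-1/2}\xi_v.\]
Then $b_v$ is orthogonal to $\Omega$, and $\|b_v\|\leq2\eps_n$. Both $b_v$ and $D_nb_v$ are excited within $\cX(v,L_n')$. Moreover,
\[\xi_v-D_nb_v=N^{1/2}(1-T/M')^{k_n}N^{-1/2}\xi_v,\]
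and this vector has norm at most $CL_{n+1}^d\eps_n^2$.

Let $S_v=\ket{b_v}\bra\Omega-\ket\Omega\bra{b_v}$, regarded as an operator on $\cX(v,L_n')$. The operator $O_v=w_{v,n}+[S_v,D_n]-\mu_v$ is self-adjoint, is supported in $X=\cX(v,3L_n')$, and has norm at most $CL_{n+1}^d\eps_n$. It satisfies $O_v\Omega=\xi_v-D_nb_v$. We set $e_{v,n}=(1-P_X)O_v(1-P_X)$. Then $\|e_{v,n}\|\leq\eps_n^{1/2}$ by \eqref{eq:small}, and
\begin{equation}\label{eq:linear}
\|w_{v,n}+[S_v,D_n]-\mu_v-e_{v,n}\|\leq CL_{n+1}^d\eps_n^2.
\end{equation}

\emph{Step 2: the next circuit.} Choose a maximal $L_n'$-separated subset of $\cX$, and assign each $v$ to a point $z$ of it within distance $L_n'$. Let $\Xi_z$ be the sum of the $S_v$ assigned to $z$. It is skew-adjoint and supported in $\cX(z,2L_n')$, and
\[\|\Xi_z\|\leq\tau_n:=CL_{n+1}^d\eps_n\leq1.\]
Each of these supports meets fewer than $9^d$ of the others. So we can arrange the gates $e^{\Xi_z}$ in $9^d$ layers. Let $\beta_n$ be conjugation by this circuit. It enlarges supports by at most $4\cdot9^dL_n'$.

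If $O$ is supported in $\cX(v,L_n')$, then only a bounded number of gates lie in its light cone. Expanding the exponentials gives
\begin{equation}\label{eq:taylor}
\|\beta_n^{\pm1}(O)-O\|\leq C\tau_n\|O\|,\qquad\Big\|\beta_n(O)-O-\sum_z[\Xi_z,O]\Big\|\leq C\tau_n^2\|O\|.
\end{equation}
Apply the first estimate to each $w_{v,n}$ and the second to each $f_v+\sum_{m<n}e_{v,m}$. After regrouping the commutators, we find
\[\beta_n\alpha_n(H)=D_n+\sum_v\big(w_{v,n}+[S_v,D_n]\big)+\sum_vw_v',\]
where $w_v'$ is self-adjoint, is supported in $\cX(v,L_{n+1})$, and has norm at most $C\tau_n^2$. Together with \eqref{eq:linear}, this gives \eqref{eq:induction} for $\alpha_{n+1}=\beta_n\alpha_n$. Indeed, $\|w_{v,n+1}\|\leq CL_{n+1}^{2d}\eps_n^2$, and this is at most $\eps_{n+1}$ by \eqref{eq:small}.

\emph{Step 3: the limit.} The circuit $\alpha_n$ enlarges supports by at most $2L_n$. So, for local $A$ and large $n$, the first estimate in \eqref{eq:taylor} applies to both $A$ and $\alpha_n(A)$. Since $\sum_n\tau_n<\infty$, the sequences $\alpha_n$ and $\alpha_n^{-1}$ converge pointwise, to an automorphism $\alpha$ and its inverse.

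Run the layers of $\beta_n$ during the time interval $[1-2^{-n},1-2^{-n-1}]$. The same estimate shows that the resulting path is pointwise continuous at time $1$. During the $n$th interval, the generator consists of terms with disjoint supports of diameter at most $L_{n+1}$ and with norms at most $C2^n\tau_n$. By \eqref{eq:small}, these norms decay faster than any power of $L_{n+1}$. Thus $\alpha$ is locally generated.

\emph{Step 4: the gap.} Let $A$ be local and put $A_n=\alpha_n(A)$. For large $n$, at most $CL_n^d$ of the $w_{v,n}$ meet the support of $A_n$. Therefore
\[\varphi_0\circ\alpha_n(A^*[H,A])=\langle A_n\Omega,D_nA_n\Omega\rangle+O(L_n^d\eps_n\|A\|^2).\]
By \eqref{eq:form}, the first term is at least $\frac12\big(\varphi_0(A_n^*A_n)-|\varphi_0(A_n)|^2\big)$. Letting $n\to\infty$, we see that $\varphi_0\circ\alpha$ is a ground state with gap at least $1/2$.

\emph{Step 5: uniqueness.} Let $\chi$ be any ground state of $H$. Then $\chi_n=\chi\circ\alpha_n^{-1}$ is a ground state of \eqref{eq:induction}. Fix $v$, and put $y(s)=\chi_n(N_{\cX(v,s)})$. For $s\geq L_n$, let $X=\cX(v,s)$ and $X^+=\cX(v,s+2L_n)$. Let $H_X$ be the sum of those terms $f_u$, $e_{u,m}$ and $w_{u,n}$ whose supporting balls meet $X$.

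Apply the ground state inequality to the operators $\ket{\Omega_X}\bra j$, where $\ket j$ runs over an orthonormal basis for $X$, and add the results. This gives
\[\chi_n(H_X)\leq\chi_n\big(\bra{\Omega_X}H_X\ket{\Omega_X}\big),\]
where the expectation inside is partial. By \eqref{eq:diag} and \eqref{eq:half},
\[H_X\geq N_X-\tfrac12N_{X^+}-Cs^d\eps_n,\qquad\bra{\Omega_X}H_X\ket{\Omega_X}\leq M'N_{X^+\setminus X}+Cs^d\eps_n.\]
Combining these inequalities, we obtain
\[y(s)\leq\frac{M'+1/2}{M'+1}\,y(s+2L_n)+Cs^d\eps_n.\]
Since $y$ grows at most polynomially, iteration yields $\chi_n(n_v)\leq y(L_n)\leq CL_n^d\eps_n$. Letting $n\to\infty$ gives $\chi\circ\alpha^{-1}(n_v)=0$ for every $v$. This forces $\chi\circ\alpha^{-1}=\varphi_0$.
\end{proof}

\section{Symmetric Hamiltonians}\label{sec:hamiltonian}

We now combine the two preceding sections, and then work out some examples.

\subsection{Compressing and averaging}

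For a bounded region $Y$, let $P_Y$ be the projection onto the reference vector of all spins and ancillas in $Y$. Let $Q_Y$ be the projection onto $\ket0$ for the ancillas in $Y$ only. With $\beta$ the circuit of Section~\ref{sec:approx}, put
\[P=\beta^{-1}(P_{B(0,50R)}),\qquad Q=Q_{B(0,71R)}.\]
The projection $P$ is supported in $B(0,71R)$, and $\varphi(P)=1$. If $A$ is supported in $B(0,29R)$, then $\beta(A)$ is supported in $B(0,50R)$, and so
\begin{equation}\label{eq:ltqo}
PAP=\varphi(A)P.
\end{equation}

Tensoring with $\ket0$ embeds the Hilbert space of the spins isometrically into that of the spins and ancillas. Let $t\in\fA$ be the image of $1-P$ under the associated completely positive map, as in \cite[\S 2]{BHMPQS}. Explicitly, $t$ acts on the spins alone, $0\leq t\leq1$, and
\[Q(1-P)Q=tQ.\]
Using the Haar probability measure on $G$, we define
\begin{equation}\label{eq:H}
h=R^{-d}\int_Gg(t)\,dg,\qquad H=\sum_{\gamma\in\Gamma}\gamma(h).
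\end{equation}
This is a symmetric Hamiltonian for the original magnet.

\begin{thm}\label{thm:main}
For every null-homotopic magnet, the Hamiltonian \eqref{eq:H} is featureless once $R$ is large enough.
\end{thm}

\begin{proof}
Apply Proposition~\ref{prop:approx} with $K=72$, and write $\delta=\delta_R$. Let $\bL$ be zero, or a lattice whose non-zero vectors have length at least $2000R$. We treat these cases together, with $H_0=H$. For $\vartheta=(\gamma,g)\in\Gamma\times G$, the proposition gives
\begin{equation}\label{eq:compare}
|\varphi_\bL(\vartheta A)-\varphi(A)|\leq2\delta\|A\|,\qquad\varphi_\bL(1-Q_Y)\leq\delta.
\end{equation}
Here $A$ is self-adjoint and supported in $B(0,71R)$, and $Y$ is contained in some ball of radius $71R$.

Choose a maximal $R$-separated set $\cX\subset\R^d/\bL$. Assign each spin and each ancilla to a nearest point of $\cX$. This divides the system into blocks, and the block of $v$ lies in $B(v,R)$. Let $n_v$ be the complement of the projection onto the reference vector of this block. Let $Q_v$ be the projection onto $\ket0$ for its ancillas.

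Similarly, assign each $\gamma\in\bL\backslash\Gamma$ to a point of $\cX$ nearest to $\gamma(0)$, and let $\Gamma_v$ be the set assigned to $v$. There are constants $c_1,c_2>0$, independent of $R$ and $\bL$, with
\[c_1\leq R^{-d}|\Gamma_v|\leq c_2.\]
Define
\[E_v=\sum_{u\in\cX,\ |u-v|\leq73R}(1-Q_u),\qquad H_v=\sum_{\gamma\in\Gamma_v}\gamma(h)+c_2E_v.\]
Then $H_v$ is supported in $B(v,74R)$, and $0\leq H_v\leq C$. We have
\[\sum_vH_v=H_\bL+H_{\mathrm{anc}},\]
where $H_{\mathrm{anc}}=c_2\sum_vE_v$ acts only on the ancillas. Its terms are non-negative and annihilate the factorized state $\omega_0$ with all ancillas equal to $\ket0$.

We first show that $H_v$ has small expectation. Since $\varphi(P)=1$, we have
\[\varphi(tQ)=\varphi\big((1-Q)(1-P)(1-Q)\big)\leq\varphi(1-Q)\leq\delta.\]
As $t$ commutes with $Q$, it follows that $\varphi(t)\leq2\delta$. By \eqref{eq:compare}, $\varphi_\bL(\vartheta t)\leq4\delta$ for every $\vartheta$. Therefore
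\begin{equation}\label{eq:upper}
\varphi_\bL(H_v)\leq C\delta.
\end{equation}

Next we bound $H_v$ from below. We use that, for $0\leq A\leq1$ and any projection $E$,
\begin{equation}\label{eq:pinch}
A\leq2EAE+2(1-E).
\end{equation}
Let $\nu_v=\beta_\bL^{-1}(n_v)$. This projection is supported in $B(v,22R)$, and $\varphi_\bL(\nu_v)=0$. Take $\vartheta=(\gamma,g)$ with $\gamma\in\Gamma_v$. Then $\vartheta^{-1}(\nu_v)$ is supported in $B(0,23R)$, and its expectation in $\varphi$ is at most $2\delta$ by \eqref{eq:compare}. So \eqref{eq:ltqo} gives
\[\vartheta(P)\,\nu_v\,\vartheta(P)\leq2\delta.\]
Applying \eqref{eq:pinch} first with $E=\vartheta(P)$ and then with $E=\vartheta(Q)$, we get
\[\nu_v\leq4\delta+2\big(1-\vartheta(P)\big)\leq4\delta+4\vartheta(t)+4\big(1-\vartheta(Q)\big)\leq4\delta+4\vartheta(t)+4E_v.\]
Integrate over $g$, sum over $\gamma\in\Gamma_v$, and multiply by $R^{-d}$. The result is
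\begin{equation}\label{eq:lower}
H_v\geq\frac{c_1}4\,\nu_v-c_2\delta.
\end{equation}

Now put $H_v'=(4/c_1)\beta_\bL(H_v)$. It is supported on the blocks with centers in $B(v,100R)$. Let $P_v$ be the projection onto the reference vector of these blocks. By \eqref{eq:upper} and \eqref{eq:lower}, there is $\delta'=C\delta$ such that
\[0\leq H_v'\leq C,\qquad H_v'\geq n_v-\delta',\qquad P_vH_v'P_v\leq\delta'.\]
Define
\[f_v=(1-P_v)(H_v'+\delta')(1-P_v),\qquad w_v=H_v'-f_v.\]
Then $f_v$ is diagonal. Since $n_v\leq1-P_v$, we have $n_v\leq f_v\leq M$ for a constant $M$. Also $\|H_v'P_v\|^2\leq\|H_v'\|\,\|P_vH_v'P_v\|\leq C\delta'$, so $\|w_v\|\leq C\sqrt\delta$.

After dividing distances by $R$, we are in the setting of Theorem~\ref{thm:stability}, with $r=100$ and with $M$ independent of $R$ and $\bL$. Fix $R$ so large that $C\sqrt{\delta_R}\leq\eps$. Then $H_\bL+H_{\mathrm{anc}}$ has a unique ground state. It has gap at least $c_1/8$, and it equals $\varphi_0\circ\alpha\circ\beta_\bL$ with $\alpha$ locally generated.

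If $\omega$ is any ground state of $H_\bL$, then $\omega\otimes\omega_0$ is a ground state of $H_\bL+H_{\mathrm{anc}}$. Hence $\omega$ is unique and
\[\omega\otimes\omega_0=\varphi_0\circ\alpha\circ\beta_\bL.\]
Restricting the gap inequality to observables of the spins shows that $\omega$ has gap at least $c_1/8$. For $\bL=0$, this proves (a) and (b) of Definition~\ref{defn:featureless}. For the other $\bL$, it proves (c).
\end{proof}

\subsection{Examples}

We end by checking the hypothesis for the magnets of the introduction.

\begin{cor}\label{cor:spins}
In each of the following cases, there is a featureless Hamiltonian which is invariant under $SU(2)$, time reversal and the space group $\Gamma$.
\begin{enumerate}[(a)]
\item All spins are positive integers, and $d$, $\Gamma$ and $\Lambda$ are arbitrary.
\item The sites are the vertices of a locally finite $\Gamma$-invariant graph, and twice the spin at each site has the same parity as its degree.
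\end{enumerate}
In particular, this holds for spin $1$ on the square lattice and for spin $1/2$ on the honeycomb lattice, with their full space groups.
\end{cor}

\begin{proof}
The charges were computed in Example~\ref{ex:su2}. In case (a), take $\kappa=0$. In case (b), we may assume that some spin is a half-integer. Take $\cV=\Lambda$, and let $\kappa(u,v)\in\Z/2$ be $1$ exactly when $u$ and $v$ are adjacent. Now apply Theorem~\ref{thm:main}.
\end{proof}

\begin{ex}
Identify a spin $1/2$ with a hard-core boson. The Hamiltonian of Corollary~\ref{cor:spins} on the honeycomb lattice conserves the number of particles. By $SU(2)$ invariance, its ground state has density exactly $1/2$. So it is a featureless Mott insulator of the kind sought in \cite{Kimchi}.
\end{ex}

\begin{ex}
Place the fundamental representation of $G=SU(3)$ on each site of the kagome lattice. Then $Z=\Z/3$ and every site has charge $1$. Let $\cV$ consist of the sites and the centers of the hexagons. Send the charge $2$ from each site to each of the two adjacent centers. A site emits $4\equiv1$ and a center receives $12\equiv0$ modulo $3$. This flow is invariant under the full space group, so the magnet has a featureless Hamiltonian.
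\end{ex}

\end{document}
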